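\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\ }

\title[Quantized blow up for the critical gKdV]{Quantized blow up for the critical gKdV equation: all the rates near the soliton for decaying data}
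\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Martel, Merle and Rapha\"el classified the flow of $u_t+(u_{xx}+u^5)_x=0$ for data $Q+\e_0$ near the soliton with $\int_{x>0}x^{10}\e_0^2<1$, and found a single blow up rate, $1/(T-t)$. We classify the flow near the soliton assuming only $\int_{x>0}x^mu_0^2<\infty$ for some real $m\ge2$, with no restriction on the size of this integral. The exponents $\nu$ for which $\|u_x(t)\|_{L^2}\sim C(T-t)^{-\nu}$ occurs in this class are exactly
$$\nu=1,\qquad \nu=\frac{2k}{4k+1}\quad(k=1,2,\dots),\qquad \frac{2m+1}{4m+3}<\nu<\frac{m-1}{2m-3}.$$
For Schwartz data the exponents are quantized: they are $\frac25,\frac49,\frac6{13},\dots$, their limit $\frac12$, and $1$, and each of them occurs. The integer $k$ is read from the order of vanishing of the residual profile on the right of the blow up point.
\end{abstract}

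\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper is about the singularities of the mass critical generalized Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0\in H^1(\RR).
\end{equation}
By \cite{KPV}, there is a maximal solution $u\in C([0,T),H^1)$, and $\|u_x(t)\|_{L^2}\to\infty$ if $T<\infty$. It conserves $\int u^2$ and $E(u)=\frac12\int u_x^2-\frac16\int u^6=E_0$. The soliton is $Q(x)=(3/\cosh^2 2x)^{1/4}$, and blow up requires $\|u_0\|_{L^2}\ge\|Q\|_{L^2}$. Slightly above this mass, negative energy forces blow up in finite or infinite time \cite{M}, with profile $Q$ \cite{MMannals}, and in finite time if the data decay on the right \cite{MMjams}.

A precise picture is due to Martel, Merle and Rapha\"el \cite{MMR1}. Set
$$\cT_\alpha=\Big\{u\in H^1:\ \inf_{\la>0,\,\sigma\in\RR}\big\|u-\la^{-\frac12}Q\big(\tfrac{\cdot-\sigma}{\la}\big)\big\|_{L^2}<\alpha\Big\}.$$
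They proved that a solution with data in
$$\mathcal A=\Big\{Q+\e_0:\ \|\e_0\|_{H^1}\ll\alpha,\ \int_{x>0}x^{10}\e_0^2<1\Big\}$$
leaves $\cT_\alpha$, or converges locally to a soliton, or blows up at the rate $1/(T-t)$. See \cite{MMNR} for the threshold between these regimes, and \cite{Sc} for the behavior after exit.

The set $\mathcal A$ imposes both decay and a \emph{bound} on a weighted norm. The bound is a real restriction, since rescaling a bubble of width $\la$ to unit size multiplies the weighted integral by $\la^{-10}$. In particular \cite{MMR1} does not say how a general Schwartz solution with slightly supercritical mass blows up.

\subsection{Exotic and quantized regimes}
Outside $\mathcal A$, solutions with $\|u_x(t)\|_{L^2}\sim C(T-t)^{-\nu}$ have been constructed for $\nu>\frac{11}{13}$ in \cite{MMR3}, for $\frac12<\nu<1$ by Manatova \cite{Ma}, and for $\nu=\frac25$ and $\frac37<\nu<\frac12$ by Martel and Pilod \cite{MP1,MP2}. According to \cite{MP2}, a construction for $\nu=\frac12$ is announced in \cite{Ma}. These are existence results, in which the bubble is driven by a well chosen tail. They do not say which rates are compatible with a given decay of the data.

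For other critical models, smooth data are expected to select a discrete sequence of rates. Such sequences are constructed in \cite{RS} for the harmonic heat flow and in \cite{JK} for the Calogero--Moser derivative NLS. For classification results for smooth solutions, see \cite{K} on the self-dual Chern--Simons--Schr\"odinger equation and \cite{JKKK} on the integrable Calogero--Moser model.

\subsection{Statement of the results}
For real $m\ge2$, let
$$\cX_m=\Big\{u_0\in H^1:\ \int_{x>0}x^mu_0^2<\infty\Big\},\qquad \cX_\infty=\bigcap_m\cX_m,\qquad c_Q=\frac12\int Q.$$
These spaces are invariant under scaling, translation and the forward flow. For $\alpha$ small, the implicit function theorem decomposes a solution in $\cT_\alpha$ as
\begin{equation}\label{dec}
u(t,x)=\frac1{\la^{\frac12}(t)}(Q+\e)\Big(t,\frac{x-\sigma(t)}{\la(t)}\Big),\quad (\e,\Lambda Q)=(\e,Q')=0,\quad\|\e\|_{L^2}\lesssim\alpha,
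\end{equation}
where $\Lambda=\frac12+y\pa_y$ and $\la,\sigma$ are $C^1$.

\begin{theorem}[Classification in $\cX_m$]\label{th1}
There is a universal $\alpha>0$ with the following property. Let $2\le m\le\infty$ and $u_0\in\cX_m\cap\cT_\alpha$. Either $u(t)$ leaves $\cT_\alpha$ at some time $t<T$, or exactly one of the following holds as $t\to T$.

\smallskip\noindent{\rm(Soliton)} $T=\infty$, $\la(t)\to\la_\infty\in(0,\infty)$, $\sigma(t)\sim t/\la_\infty^2$, and $\e(t)\to0$ in $H^1_\loc$.

\smallskip\noindent{\rm(Rate one)} $T<\infty$, $\la(t)\sim\ell_0(T-t)$ and $\sigma(t)\sim\ell_0^{-2}(T-t)^{-1}$ for some $\ell_0>0$.

\smallskip\noindent{\rm(Quantized)} $T<\infty$, $\sigma(t)\to\sigma_*\in\RR$, and for some integer $1\le k<m+\frac12$ and some $\kappa>0$,
\begin{equation}\label{quant}
\la(t)\sim\kappa^2(\sigma_*-\sigma(t))^{2k}\sim\kappa^{\frac2{4k+1}}\big((4k+1)(T-t)\big)^{\frac{2k}{4k+1}}.
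\end{equation}

\noindent{\rm(Degenerate)} $T<\infty$, and either $\sigma(t)\to\sigma_*\in\RR$ with $\la=O((\sigma_*-\sigma)^\gamma)$ for all $\gamma<2m+1$, or $\sigma(t)\to+\infty$ with $\la=o(\sigma^{-\gamma})$ for all real $\gamma\le m-1$.

\smallskip
In the last three cases $\|u_x(t)\|_{L^2}\sim\|Q'\|_{L^2}/\la(t)$. When $\sigma(t)\to\sigma_*\in\RR$, $u(t)$ has a weak limit $u^*$ in $H^m(\sigma_*,\infty)$. The regime is then {\rm(Quantized)} if and only if $\pa_x^{k-1}u^*(\sigma_*^+)\ne0$ for some integer $1\le k<m+\frac12$. In that case \eqref{quant} holds with the least such $k$ and
$$\kappa=\frac{(-1)^k}{k!\,c_Q}\,\pa_x^{k-1}u^*(\sigma_*^+).$$
\end{theorem}

This classification is optimal for every $m$. Define
$$\Sigma_\infty=\Big\{\frac{2k}{4k+1}:k\ge1\Big\}\cup\Big\{\frac12,1\Big\},\qquad
\Sigma_m=\Sigma_\infty\cup\Big(\frac{2m+1}{4m+3},\frac{m-1}{2m-3}\Big).$$

\begin{theorem}[The set of blow up exponents]\label{th2}
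There is a universal $\alpha_0>0$ such that the following holds for all $2\le m\le\infty$.

\noindent{\rm(i) Rigidity.} Let $u_0\in\cX_m$ with $\|u_0\|_{L^2}\le\|Q\|_{L^2}+\alpha_0$, and assume $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T\le\infty$. Then $T<\infty$ and
$$\liminf_{t\to T}\frac{\log\|u_x(t)\|_{L^2}}{|\log(T-t)|}\in\overline{\Sigma_m}.$$
If $(T-t)^\nu\|u_x(t)\|_{L^2}$ stays between two positive constants, then $\nu\in\Sigma_m$.

\noindent{\rm(ii) Existence.} For each $\nu\in\Sigma_m$ there are data $u_0\in\cX_m$ with negative energy, arbitrarily close to $Q$ in $H^1$, such that $T<\infty$ and $(T-t)^\nu\|u_x(t)\|_{L^2}$ has a limit in $(0,\infty)$. If $\nu\in\Sigma_\infty$, one can take $u_0$ in the Schwartz class.
\end{theorem}

\noindent{\bf Comments on the results}

\smallskip\noindent{\it 1. Comparison with \cite{MMR1}.} We lower the weight from $x^{10}$ to $x^2$ and drop the bound on the weighted norm. The second change alters the answer. For the weight of \cite{MMR1},
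$$\Sigma_{10}=\Big\{\frac25,\frac49,\frac6{13},\dots,\frac{20}{41}\Big\}\cup\Big(\frac{21}{43},\frac9{17}\Big)\cup\{1\}.$$
Even Schwartz decay does not make the rate $1/(T-t)$ universal. The exponent $1$ is isolated in $\Sigma_m$ exactly when $m>2$.

\smallskip\noindent{\it 2. Comparison with the constructions.} The new point in (ii) is the decay of the data, which is the best allowed by (i). A relation between the rate and the residual profile appears in the examples of \cite{MP2}. In Theorem \ref{th1} it is derived for general solutions.

\smallskip\noindent{\it 3. What is not treated.} We do not study the stability of the regimes. We also do not extend to $\cX_m$ two other statements of \cite{MMR1}: the description of the residual profile in the (Rate one) case, and the exclusion of (Soliton) at zero energy.

\medskip\noindent{\bf Notation.} We write $L=-\pa_y^2+1-5Q^4$, $\cL=\pa_yL$, $(f,g)=\int fg$ and $\|f\|_\loc^2=\int f^2e^{-|y|}$. A smooth function is in $\mathcal Y$ if it and each of its derivatives is bounded by a polynomial times $e^{-|y|}$. The function $\chi$ is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, with $\chi'=ce^{-1/(y(1-y))}$ on $(0,1)$.

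\subsection{Strategy of the proof}
\emph{(i) Formal law.} Let $F=\la^{1/2}$, and let $f$ be the radiation in front of the bubble. The formal computation of \cite{MMR3} can be written
$$\frac{dF}{d\sigma}=\frac{f(\sigma)}{c_Q}-\frac\ell2F^3,\qquad dt=F^4d\sigma,$$
with $\ell$ constant. The term $\ell F^3$ produces the rate $1/(T-t)$. When it is negligible, $c_QF$ is a primitive of $f$, and blow up occurs at a zero of this primitive. Decay on the right makes $f$ regular by Kato smoothing, and a zero of order $k$ gives \eqref{quant}.

\emph{(ii) Monotonicity (Sections 2--4).} For a general solution there is no given tail to subtract. We treat the height of the incoming radiation as an extra parameter $p$, attached to the odd resonance used in \cite{MP1,MP2}. A functional at the $\dot H^1$ level, corrected by $\pm p^3$, bounds $\e$ by a power of $\la$. Together with a weighted $L^2$ estimate, this separates (Soliton) and (Rate one) from the regimes driven by the tail.

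\emph{(iii) Regularity up to the blow up time (Sections 5 and 6).} We prove Sobolev bounds, uniform up to $T$, from a distance $\la^{3/4}$ in front of the bubble. The method adapts the moving cutoffs of \cite{ILP}. The $L^1$ type identity of \cite{MMjams} then justifies the formal law.

\emph{(iv) Existence (Section 7).} The same estimates allow a finite dimensional topological argument, in the spirit of \cite{MMR3}. Its unknowns are the blow up time and Taylor coefficients of the radiation.

\section{Profiles and decomposition close to the soliton}

\subsection{Known facts}
We use the following results.

\smallskip\noindent(F1) \cite[Lemma 5.1]{MMR1}. For each $\alpha>0$ there is $\alpha'>0$ such that $|\int v^2-\int Q^2|\le\alpha'$ and $E(v)\le\alpha'\int v_x^2$ imply $v\in\cT_\alpha$ or $-v\in\cT_\alpha$.

\smallskip\noindent(F2) Kato's identities \cite{Kato,MMR1}. For a weight $\Omega(t,x)$,
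\begin{align*}
\frac d{dt}\int u^2\Omega&=-3\int u_x^2\Omega_x+\int u^2\big(\Omega_t+\Omega_{xxx}+\tfrac53u^4\Omega_x\big),\\
\frac d{dt}\int\big(u_x^2-\tfrac13u^6\big)\Omega&=-\int\big((u_{xx}+u^5)^2+2u_{xx}^2\big)\Omega_x\\
&\quad+\int u_x^2\big(\Omega_t+\Omega_{xxx}+10u^4\Omega_x\big)-\tfrac13\int u^6\Omega_t.
\end{align*}
The first one shows that weighted $L^2$ norms on the right stay finite for $t<T$. As usual, identities of this type are justified for $H^1$ solutions by truncating the weights and approximating by smooth solutions.

\smallskip\noindent(F3) \cite[Theorem 1.2]{ILP}. If $m$ is an integer and $u_0\in\cX_m$, then $u(t)\in H^m(x_0,\infty)$ for $0<t<T$ and all $x_0$. The bound depends only on $m,t,x_0$, $\int_{x>0}x^mu_0^2$ and $\sup_{[0,t]}\|u\|_{H^1}$. For the Airy equation $f_t+f_{xxx}=0$ the same holds locally uniformly in $t>0$, and for real $m$ by interpolation. The Airy group also preserves $H^m\cap L^2(|x|^mdx)$, and $f(0)\in H^{n-1}$ implies $\langle x\rangle^{-1}f\in L^2_\loc(\RR,H^n)$; see \cite{Kato,KPV}.

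\subsection{Structure of the linearized flow}
Recall that $LQ'=0$, $L\Lambda Q=-2Q$ and $(Q,\Lambda Q)=0$. By \cite[Proposition 2.2]{MMR1} there is a solution of $\cL P=\Lambda Q$ with
$$P'\in\mathcal Y,\quad P(-\infty)=c_Q,\quad P(+\infty)=0,\quad(P,Q)>0,\quad(P,Q')=0.$$
We subtract a multiple of $\Lambda Q$ so that also $(P,\Lambda Q)=0$. The displayed properties are unchanged. With $Z(y)=\frac12(P(-y)-P(y))$ and a constant $c_P$, we then have
$$\cL P=\Lambda Q+c_PQ',\qquad\cL Z=-\Lambda Q,\qquad Z(\pm\infty)=\pm\tfrac12c_Q,\qquad Z\perp Q,\ Q',\ \Lambda Q.$$
Let $H^k_a=\{v:e^{ay}v\in H^k\}$. Let $\Pi$ be the projection onto $\{Q,Q',\Lambda Q\}^\perp$ along the $\cL$-invariant space $\mathcal Z=\mathrm{span}(P,Q',\Lambda Q)$. The next lemma is proved in the Appendix.

\begin{lemma}[Linear Lyapunov form]\label{lin}
There are $a\in(0,\frac1{100})$ and a bounded nonnegative symmetric bilinear form $B$ on $H_a^{-2}$ such that $B(\cdot,v)=0$ for $v\in\mathcal Z$, and $2B(v,\cL v)=-\|\Pi v\|_{H_a^{-2}}^2$ for $v\in H^1_a$.
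\end{lemma}

\subsection{Two decompositions}
We fix this $a$ and take $A$ large. In Sections 2 and 3, constants are independent of $A$ and $\alpha$ unless written $C_A$. The letter $\delta$ denotes quantities that can be made arbitrarily small by taking $A$ large and then $\alpha$ small.

Let $\omega(y)=\int_{-\infty}^ye^{g}$, where $g$ is smooth, $g(0)=0$, $|g'|,|g''|\le\frac14$, and
$$g'=a\ \text{ on }(-\infty,0],\qquad g'=\tfrac14\ \text{ on }[2,A],\qquad g'=-a\ \text{ on }[A+2,\infty).$$
Then $|\omega'''|\le\frac12\omega'$, $\omega'\gtrsim e^{-a|y|}$, $\omega'\lesssim\omega\lesssim e^{|y|/4}$, and $\omega'\approx e^{A/4}$ on $[A,A+1]$. Moreover
\begin{equation}\label{om}
\omega+e^{ay}+\langle y\rangle^2e^{2ay}\lesssim\omega'\ \ (y\le A+1),\qquad\omega(+\infty)-\omega\lesssim\omega'\ \ (y\ge A).
\end{equation}

Let $u$ be a solution in $\cT_\alpha$. Set $ds/dt=\la^{-3}$, $\mu=\la_s/\la$ and $\xi=\sigma_s/\la-1$. Then
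\begin{equation}\label{eqe}
\e_s=\cL\e+\mu\Lambda(Q+\e)+\xi(Q+\e)_y-N_y,\qquad N=(Q+\e)^5-Q^5-5Q^4\e,
\end{equation}
with $|N|\lesssim Q\e^2+|\e|^5$. Conservation of energy gives
\begin{equation}\label{en}
2\la^2E_0=-2(\e,Q)+(1+O(\alpha^4))\|\e_y\|_{L^2}^2+O(\|\e\|_\loc^2).
\end{equation}
We write
$$\e=q+\eta,\qquad q=bP+pZ,\qquad b=(\e,Q)/(P,Q),$$
so that $\Pi\eta=\eta$, with one of two choices of $p$:
$$\text{(I)}\quad p=0;\qquad\qquad\text{(II)}\quad p\text{ is defined by }(\eta,\chi'(\cdot-A))=0.$$
In both cases we set
$$\rho=|b|+|p|,\qquad\cN=\int\eta^2\omega',\qquad\cD=\int(\eta_y^2+\eta^2)\omega'.$$
We have $\rho+\sup_k\|\eta\|_{L^2(k,k+1)}\lesssim\alpha$. The Gagliardo--Nirenberg inequality on unit intervals and H\"older's inequality therefore give
\begin{equation}\label{gn}
\int|\eta|^k\omega'\lesssim\alpha^{k-2}\cD\quad(2\le k\le6),\qquad\int\langle y\rangle^3\eta^2\omega'\le\delta\cN^{\frac9{10}},\qquad\cN\le\delta.
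\end{equation}
With $\mu_1=\mu+b-p$ and $\xi_1=\xi+c_Pb$, the equation of $\eta$ is
\begin{equation}\label{eqeta}
\begin{aligned}
\eta_s&=\cL\eta+\mu_1\Lambda Q+\xi_1Q'+\mu\Lambda\eta+\xi\eta_y-N_y+S,\\
S&=-(b_s-\tfrac12\mu b)P-(p_s-\tfrac12\mu p)Z+(\mu y+\xi)q_y.
\end{aligned}
\end{equation}

\subsection{Modulation equations}

\begin{lemma}[Modulation equations]\label{mod}
In both cases,
\begin{equation}\label{mod1}
|\mu_1|+|\xi_1|\lesssim\|\eta\|_\loc+\rho^2+\cD,\qquad|b_s|\lesssim\rho^2+\cD.
\end{equation}
In case {\rm(II)},
\begin{equation}\label{modp}
|p_s-\tfrac12\mu p|\lesssim e^{-A/8}(\cN^{\frac12}+\rho^2+\cD).
\end{equation}
In case {\rm(I)}, with $R=P-LP\in\mathcal Y$ and $J=(\e,R)/(P,Q)$,
\begin{equation}\label{modb}
b_s\le-b^2+C\cD,\qquad|b_s-2\mu b+bJ_s|\lesssim|b|^3+\cD.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{gn}, $\int|N|e^{-|y|/2}\lesssim\rho^2+\cD$. Testing \eqref{eqeta} against $\Lambda Q$ and $Q'$, which are orthogonal to $P$ and $Z$, gives the bound on $\mu_1,\xi_1$. Testing \eqref{eqe} against $Q$ gives $(P,Q)b_s=(N,Q')$. This proves \eqref{mod1}.

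For \eqref{modp}, test \eqref{eqeta} against $\chi'(\cdot-A)$. The term $\cL\eta$ gives $O(\|\eta\|_{L^2(A,A+1)})=O(e^{-A/8}\cN^{1/2})$. Terms containing $Q$, $P$ or $q_y$ carry a factor $e^{-A/2}$. The others are at most $C_A(|\mu|+|\xi|)\cN^{1/2}+C\rho^5+C\alpha^3\cD$, which is acceptable for $\alpha$ small.

In case (I), we have $\e^2=2bP\e-b^2P^2+\eta^2$, so
\begin{equation}\label{bs}
(P,Q)b_s=20b\int Q^3Q'P\e-10b^2\int Q^3Q'P^2+O(|b|^3+\cD).
\end{equation}
One checks that $LR'=\cL P+20Q^3Q'P+2Q$, $(R,\Lambda Q)=2(P,Q)$ and $(R,Q')=0$. Since $(P,LR')=-(\cL P,R)=-2(P,Q)$, we get $10\int Q^3Q'P^2=-2(P,Q)$. Hence $b_s=-2b^2+O(|b|\|\eta\|_\loc+|b|^3+\cD)$, which gives the first bound. Testing \eqref{eqe} against $R$ gives
$$20\int Q^3Q'P\e=(P,Q)(2\mu-2b-J_s)+O(b^2+\cD).$$
Inserted in \eqref{bs}, this gives the second bound, which is the law of $b/\la^2$ found in \cite{MMR1}.
\end{proof}

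\section{Monotonicity formulas}

\subsection{The soliton core}
Let $\chi_A=1-\chi(\cdot-A)$, $|v|_*=\|\chi_Av\|_{H_a^{-2}}$ and $\cK=B(\chi_A\eta,\chi_A\eta)$. By \eqref{om}, $0\le\cK\lesssim|\eta|_*^2\lesssim\cN$.

\begin{lemma}\label{core}
In both cases, $\cK_s+\frac12|\eta|_*^2\le\delta\cD+C\rho^4$.
\end{lemma}

\begin{proof}
Let $v=\chi_A\eta$. By \eqref{eqeta}, $v_s=\cL v+h$ modulo $\mathcal Z$, and we claim
$$\|h\|_{H_a^{-2}}\le\delta\cN^{\frac12}+C(\rho^2+\cD).$$
The commutator $[\chi_A,\cL]$ has order two and is supported in $[A,A+1]$, so it contributes $Ce^{(a-1/8)A}\cN^{1/2}$. The functions $\chi_AP$, $\chi_AQ'$, $\chi_A\Lambda Q$ are within $Ce^{-A/2}$ of $\mathcal Z$. The term in $Z$ is controlled by \eqref{modp} and $|Z|_*\lesssim e^{aA}$. Finally, \eqref{om} and the embedding $L^1\subset H^{-1}$ give
$$|\Lambda\eta|_*+|\eta_y|_*\lesssim\cN^{\frac12},\qquad|q_y|_*+|yq_y|_*\lesssim\rho,\qquad|N_y|_*\lesssim\int_{y<A+1}e^{ay}|N|\lesssim\rho^2+\cD.$$
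With \eqref{mod1}, this proves the claim. Since $\Pi\eta=\eta$, we also have $\|\Pi v-v\|_{H^{-2}_a}\le\delta\cN^{1/2}$. The lemma follows from $\cK_s=-\|\Pi v\|_{H^{-2}_a}^2+2B(v,h)$ and $|\eta|_*\le\delta$.
\end{proof}

For each $\theta>0$ there is $C_\theta$ such that, for all large $A$ and $i=0,1$,
\begin{equation}\label{interp}
\|\pa_y^i\eta\|_\loc^2\le\theta\sum_{l\le i+1}\int(\pa_y^l\eta)^2\omega'+C_\theta|\eta|_*^2.
\end{equation}
Indeed $e^{-|y|}\ll\omega'$ outside a large fixed interval, and on this interval we interpolate between $H^{-2}$ and $H^{i+1}$.

\subsection{Monotonicity at the $L^2$ level}
Let $h$ be smooth and nondecreasing, with $h=0$ for $y\le0$ and $h=y$ for $y\ge1$.

\begin{proposition}\label{L2}
Consider case {\rm(I)}. For a suitable constant $K$, the functionals
$$\cH_0=\int\eta^2\omega+K\cK,\qquad\cH=\int\eta^2\omega\,\Big(\frac\sigma2+\la h\Big)^2+K\sigma^2\cK$$
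satisfy the following. First, for a constant $K'>0$,
\begin{equation}\label{H0}
(b+K'\cH_0)_s+c(b^2+\cD)\le0.
\end{equation}
Second, if $u_0\in\cX_2$, then as long as $\la\le\alpha\sigma$,
\begin{equation}\label{H2}
\cH_s+c\sigma^2\cD\le C\sigma^2b^4+C\cD\cH.
\end{equation}
\end{proposition}

\begin{proof}
Let $(W,w)$ be $(1,1)$ or $((\sigma/2+\la h)^2,\sigma^2)$, so that $w\lesssim W\lesssim w\langle y\rangle^2$. Put $\Omega=\omega W$, $\cD_\Omega=\int(\eta_y^2+\eta^2)\Omega_y\gtrsim w\cD$ and $D=\pa_s-(1+\xi+\mu y)\pa_y$. From \eqref{eqeta},
\begin{align*}
\frac d{ds}\int\eta^2\Omega={}&-3\int\eta_y^2\Omega_y+\int\eta^2(D\Omega+\Omega_{yyy})\\
&+2\int\eta\Omega\big[\mu_1\Lambda Q+\xi_1Q'-(5Q^4\eta)_y+S\big]-2\int\eta\Omega N_y.
\end{align*}
For $y\ge1$ we have $DW=-\frac12(1+\xi)W_y$ and $W_{yyy}=0$. For $y\le1$ we have $|DW|\lesssim\alpha(1+|\mu|+|\xi|)W$. The first three $y$-derivatives of $W$ are $O(\alpha W)$. Hence
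$$D\Omega+\Omega_{yyy}\le-\tfrac13\Omega_y+C(|\mu|+|\xi|)\Omega_y+Cw|\mu|\langle y\rangle^3\omega'.$$
By \eqref{gn} and \eqref{mod1}, the last two terms contribute at most $\delta(\cD_\Omega+wb^4)+C\cD\int\eta^2\Omega$. Since $\int\langle y\rangle^4P^2\omega^2/\omega'\lesssim1$, the bracket contributes at most
$$Cw\big(\|\eta\|_\loc^2+(b^2+\cD)\cN^{\frac12}\big).$$
Next write $N=\sum_{k=0}^5c_k(s,y)\eta^k$. The quantity $|c_k|+e^{|y|/2}|\pa_yc_k|$ is $O(b^2)$ for $k=0$, $O(|b|)$ for $k=1$, and $O(1)$ otherwise. We have
$$\int\eta\Omega(c_k\eta^k)_y=\frac1{k+1}\int\eta^{k+1}(\Omega\,\pa_yc_k-kc_k\Omega_y).$$
The first bound in \eqref{gn} also holds for the weight $\Omega_y$. Thus $|\int\eta\Omega N_y|\le Cwb^2\cN^{1/2}+\delta\cD_\Omega$. Altogether,
$$\frac d{ds}\int\eta^2\Omega+cw\cD\le Cw(\|\eta\|_\loc^2+b^4)+C\cD\int\eta^2\Omega.$$
We use \eqref{interp} and add $Kw$ times Lemma \ref{core}, choosing $K$ before $A$. Since $|w_s|\cK\le\delta w\cD$, this gives \eqref{H2}. For $W=1$ we have $\int\eta^2\omega\le\delta$, so $(\cH_0)_s+c\cD\le Cb^4$. With \eqref{modb}, this gives \eqref{H0}.
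\end{proof}

\subsection{Monotonicity at the $\dot H^1$ level}
The next estimate uses no decay.

\begin{proposition}\label{H1}
Consider case {\rm(II)} on an interval $[t_0,t_1)$ where $\la\le1$ and $\la^2|E_0|\le\alpha$. Let $M\ge1$ be such that
\begin{equation}\label{M}
|E_0|+\la^{-2}\big(\|\eta_y\|_{L^2}^2+\max(p,0)^3\big)+\la^{-\frac54}|p|^3\le M\quad\text{at }t=t_0.
\end{equation}
Then on $[t_0,t_1)$,
$$|b|\le C_A(M\la^2+p^2),\qquad\|\eta_y\|_{L^2}^2+|p|^3\le C_AM\la^{\frac54}.$$
\end{proposition}

\begin{proof}
By \eqref{en}, $\|\e\|_{H^1}^2\lesssim\alpha$. Since $\eta$ vanishes somewhere in $[A,A+1]$, integration by parts on each side of that point and \eqref{om} give
\begin{equation}\label{poinc}
\cD\lesssim\int\eta_y^2\omega'\le C_A\|\eta_y\|_{L^2}^2\le\delta.
\end{equation}

\step1{The energy of the radiation.}
Let $\cO=\int(\eta_y^2-\frac13\e^6)(1+\omega)$, $w=\eta_{yy}+\e^5$ and $N_0=N-\e^5$. We rewrite \eqref{eqeta} and \eqref{eqe} as
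\begin{align*}
\eta_s&=\mu\Lambda\eta+(1+\xi)\eta_y-w_y+G,&G&=\mu_1\Lambda Q+\xi_1Q'-(5Q^4\eta+N_0)_y+S,\\
\e_s&=\mu\Lambda\e+(1+\xi)\e_y-w_y+G_1,&G_1&=\mu\Lambda Q+\xi Q'-(5Q^4\e+N_0+q_{yy})_y.
\end{align*}
Integrating by parts,
\begin{align*}
\cO_s-2\mu\cO={}&-\int(w^2+2\eta_{yy}^2)\omega'+\int\eta_y^2\omega'''-\int(1+\xi+\mu y)\big(\eta_y^2-\tfrac13\e^6\big)\omega'\\
&+10\int\e^4\e_y\eta_y\omega'+2\int(1+\omega)(\eta_yG_y-\e^5G_1).
\end{align*}
We have $|\mu|+|\xi|\lesssim\rho+\cD^{1/2}$ and $|\e|\lesssim\rho+|\eta|\lesssim\alpha^{1/2}$. By H\"older, $\int|y|(\eta_y^2+\eta^2)\omega'\le\delta\cD^{9/10}$. Also $|G_1|\lesssim e^{-3|y|/4}(\rho+\cD^{1/2}+|\eta|+|\eta_y|)$. So the terms containing $\xi+\mu y$, $\e^6$, $\e^4\e_y$ or $G_1$ are bounded by $\delta(\cD+\rho^4)$.

All terms of $G_y$ are exponentially localized, because $P',Z'\in\mathcal Y$. Let $\cD_2=\cD+\int\eta_{yy}^2\omega'$. We integrate by parts once in the term $(5Q^4\eta+N_0)_{yy}$, and use $|(N_0)_y|\lesssim Q(\rho^2+|\eta|+|\eta_y|)$ and Lemma \ref{mod}. This gives
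$$\Big|\int(1+\omega)\eta_yG_y\Big|\lesssim\cD_2^{\frac12}\big(\|\eta\|_\loc+\|\eta_y\|_\loc+\rho^2+\delta\cD^{\frac12}\big).$$
By \eqref{poinc}, it follows that $\cO_s-2\mu\cO+c\cD_2\le C(\|\eta\|_\loc^2+\|\eta_y\|_\loc^2+\rho^4)$. By \eqref{interp} and Lemma \ref{core}, $\cF=\cO+K\cK$ satisfies, for $K$ large,
\begin{equation}\label{F}
\cF_s-2\mu\cF+c\cD\le C_1(p^4+b^4),
\end{equation}
with $c,C_1$ independent of $A$.

We have $\|\e\|_{L^\infty}^2\lesssim\|\e\|_{L^2}\|\eta_y\|_{L^2}+\rho\|\e\|_{L^\infty}$, hence $\int\e^6\lesssim\alpha^2(\|\eta_y\|_{L^2}^2+\rho^4)$. Therefore
\begin{equation}\label{coer}
\tfrac12\|\eta_y\|_{L^2}^2-\rho^4\le\cF\le C_A\|\eta_y\|_{L^2}^2.
\end{equation}

\step2{Cubic corrections.}
Since $\mu=p-b+\mu_1$, Lemma \ref{mod} gives
$$(p^3)_s-2\mu p^3=-\tfrac12\mu p^3+3p^2(p_s-\tfrac12\mu p)=-\tfrac12(p^4-bp^3)+O\big(\delta(\cD+\rho^4)\big).$$
Set $\cE_\pm=\la^{-2}(\cF\pm100C_1p^3)$. By \eqref{F},
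\begin{equation}\label{Epm}
\la^2(\cE_\pm)_s\le2C_1(p^4+b^4)\mp50C_1(p^4-bp^3).
\end{equation}
In particular $\la^2(\cE_+)_s\le-C_1(p^4+b^4)+Cb^4$. By \eqref{en}, \eqref{poinc} and \eqref{coer},
$$|b|\le C_A\big(\la^2|E_0|+\la^2\max(\cE_+,0)+p^2\big).$$
We use this for one factor of $Cb^4$, and absorb $C_A|b|^3p^2$. We get
$$(\cE_+)_s\le C_A|b|^3\big(|E_0|+\max(\cE_+,0)\big).$$
By \eqref{H0}, $\int b^2ds\le C_A\alpha$. Gronwall's lemma gives $\cE_+\le C_AM$, and the bound on $b$ follows.

\step3{Bound on $p$.}
Suppose that $\cE_-\ge C'M$ at some time, with $C'$ large depending on $A$. Comparing with $\cE_+\le C_AM$, we find $p<0$ and $M\la^2\le|p|^3$. By step 2 and \eqref{coer}, $|b|\le C_Ap^2$ and $\|\eta_y\|_{L^2}^2\le C_A|p|^3$. Consequently $\mu=(1+O(\delta))p$ and $\la^2\cE_-\ge99C_1|p|^3$. Then \eqref{Epm} gives
$$(\cE_-)_s\le53C_1\la^{-2}p^4\le-\tfrac34\mu\cE_-.$$
So $\la^{3/4}\cE_-$ is nonincreasing whenever it exceeds $C'M$, and $\la^{3/4}\cE_-\le C_AM$ on $[t_0,t_1)$. The bounds on $\cE_\pm$ give $\cF+100C_1|p|^3\le C_AM\la^{5/4}$. We conclude by \eqref{coer} and the bound on $b$.
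\end{proof}

From now on $A$ and $\alpha$ are fixed, and $\cN,\cD$ refer to case (I). By \eqref{H0},
\begin{equation}\label{int}
\int(b^2+\cD)\,ds\lesssim\sup_t\|\e(t)\|_{L^2}.
\end{equation}
The parameter $p$ of case (II) satisfies $p^2\lesssim\cN$. Thus Proposition \ref{H1} gives, with constants depending only on $M$,
\begin{equation}\label{power}
\begin{gathered}
|b|\lesssim\la^2+\cN,\qquad|\mu|+|\xi|+\|\e_y\|_{L^2}\lesssim\la^{\frac5{12}},\\
|\e(y)|\lesssim\la^{\frac5{12}}+\la^{\frac58}|y|^{\frac12},\qquad\|\e_y\|_{L^2(y>\la^{-1/4})}\lesssim\la^{\frac58}.
\end{gathered}
\end{equation}
In particular, if $u$ stays in $\cT_\alpha$ and $\la\to0$ as $t\to T$, then \eqref{power} holds near $T$ and $\la\|u_x\|_{L^2}\to\|Q'\|_{L^2}$.

\section{Rigidity near the soliton}

\begin{proposition}\label{rig}
Let $u_0\in\cX_2$ and $u(t)\in\cT_\alpha$ on $[0,T)$. Then either {\rm(Soliton)} holds, or {\rm(Rate one)} holds, or
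\begin{equation}\label{tail}
T<\infty,\quad\la\to0,\quad\la\sigma\to0,\quad\int_0^\infty\la^2ds<\infty,\quad\sigma\text{ has a limit in }\RR\cup\{+\infty\}.
\end{equation}
\end{proposition}

\begin{proof}
\step1{Change of variables.}
By \eqref{mod1} and \eqref{int}, $\mu,\xi\in L^1(ds)+L^2(ds)$. If $s$ stayed bounded as $t\to T$, then $\log\la$ would be bounded and $T$ finite, while $\|u_x\|_{L^2}$ would be bounded by \eqref{en}. So $s\to\infty$, and
\begin{equation}\label{slow}
\int_s^{s+1}(|\mu|+|\xi|)\to0.
\end{equation}
The functions $b^2$, $J^2$ and their derivatives are integrable, so $b,J\to0$. By \eqref{H0}, $b+K'\cH_0\ge0$.

Write $\mu=-b+\mu_\flat+\mu_\sharp$, with $|\mu_\flat|\lesssim\cN^{1/2}$ and $|\mu_\sharp|\lesssim b^2+\cD$. Set
$$\tilde\la=\la\exp\int_s^\infty\mu_\sharp\sim\la,\qquad\zeta=1+\int_0^s\tilde\la,\qquad\text{so that}\quad\tilde\la_s=(-b+\mu_\flat)\tilde\la.$$
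If $\zeta$ is bounded, then \eqref{slow} shows that $\la\to0$ and $\sigma$ converges, and \eqref{tail} holds. We now assume $\zeta\to\infty$. Then \eqref{slow} gives $\sigma\sim\zeta$ and $\la=o(\zeta)$.

\step2{Convergence of $\la$.}
For large $s$, \eqref{H2} applies, and $\max(-b,0)\lesssim\zeta^{-2}\cH$. By \eqref{modb}, for any $\theta>0$,
\begin{align*}
(\zeta^2b^3)_s&\le-2\zeta^2b^4+\tilde\la^2b^2+C\zeta^2b^2\cD,\\
(\tilde\la^2)_s&\le-2|b|\tilde\la^2+\theta\zeta^2\cD+C_\theta\tilde\la^2\zeta^{-2}(\cH+\tilde\la^2).
\end{align*}
Let $\cG=\cH+K''\zeta^2b^3+\tilde\la^2$, with $K''$ large. For large $s$ we have $\cG\ge\frac12\cH+\tilde\la^2$ and
$$\cG_s+c\zeta^2\cD+|b|\tilde\la^2\le C(\cD+\tilde\la^2\zeta^{-2})\cG.$$
Now $\tilde\la^2\zeta^{-2}ds=\tilde\la\zeta^{-2}d\zeta=o(1)\,d\zeta/\zeta$. Gronwall's lemma first gives $\cG\lesssim\zeta$. Then $\tilde\la\lesssim\zeta^{1/2}$, and a second application gives
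\begin{equation}\label{wt}
\cH+\la\lesssim1,\qquad\int^\infty(\zeta^2\cD+|b|\la^2)\,ds<\infty.
\end{equation}
Since $\la^2\cN^{1/2}\le\zeta^2\cD+\la^4\zeta^{-2}$, the function $(\tilde\la^2)_s$ is integrable. So $\la\to\la_\infty\ge0$.

If $\la_\infty>0$, then $T=\infty$ and $\sigma\sim t/\la_\infty^2$. By \eqref{wt}, $\e\to0$ in $L^2_\loc$ and $\int_{y>0}y^2\e^2$ is bounded. By \eqref{en}, $\e$ is bounded in $H^1$. Applying (F3) on time intervals of fixed length, we see that $\e$ is bounded in $H^2_\loc$ for $t\ge1$. This gives (Soliton).

\step3{The case $\la_\infty=0$.}
Let $\tilde F=\tilde\la^{1/2}$ and $g=\cN^{1/2}/\tilde F$. By \eqref{wt}, $\zeta g\in L^2(d\zeta)$, so $\int_\zeta^\infty g=o(\zeta^{-1/2})$. By \eqref{power},
$$\tilde F_\zeta=\frac{-b+\mu_\flat}{2\tilde F},\qquad|\tilde F_\zeta|\le C(\tilde F^3+g).$$

Suppose that $\zeta\la\to0$. Then $(\zeta^{1/4}\tilde F)_\zeta\ge-C\zeta^{1/4}g$ for large $\zeta$, so $\tilde F(\zeta)\le C\int_\zeta^\infty(\zeta'/\zeta)^{1/4}g\,d\zeta'$. By Hardy's inequality, $\tilde F\in L^2(d\zeta)$. This means $\int\la^2ds<\infty$, and \eqref{tail} holds.

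Suppose instead that $\limsup\zeta\la>0$. The function $G=\tilde F-C\int_\zeta^\infty g$ satisfies $G_\zeta\ge-C\tilde F^3$. If $c>0$ is small and $\zeta$ is large, $\zeta^{1/2}G$ is therefore increasing whenever it lies in $[c,2c]$. Hence $\la\gtrsim1/\zeta$. By \eqref{modb}, $\ell=be^J/\la^2$ satisfies
$$|\ell_s|\lesssim\la^{-2}\cD+b^2|\ell|,$$
so $\ell$ has a limit $\ell_0$ by \eqref{wt}. The function $V=\big(\tilde F+\int_\zeta^\infty\mu_\flat/(2\tilde F)\big)^{-2}$ satisfies $V\sim1/\la$ and $V_\zeta=(1+o(1))\ell$. Thus $\ell_0\ge0$.

If $\ell_0=0$, then $\vartheta(\zeta)=\sup_{\zeta'\ge\zeta}V(\zeta')/\zeta'$ tends to $0$, and $|V_\zeta|\lesssim\int_s^\infty V^2\cD\lesssim\vartheta^2$. Hence
$$\vartheta(4\zeta)\le\tfrac14\vartheta(\zeta)+C\vartheta(\zeta)^2\le\tfrac13\vartheta(\zeta).$$
So $\vartheta\lesssim\zeta^{-3/4}$ and $V$ is bounded, a contradiction. Therefore $\ell_0>0$ and $\la\sim1/(\ell_0\zeta)$. Since $dt\sim\la^2d\zeta$, this is (Rate one).
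\end{proof}

\section{Regularity in front of the soliton}\label{front}

In this section $u$ is a solution in $\cT_\alpha\cap\cX_2$ on $[t_0,t_1)$, with $t_1-t_0\le1$. We assume \eqref{power} and
$$\sigma\ge-1,\qquad\la\sigma\le1,\qquad\la\le\la_*.$$
We set
$$X=2+x,\qquad z_j(t)=\sigma+j\la^{\frac34},\qquad I_j=(z_j(t),\infty),\qquad\chi_j=\chi\big(\la^{-\frac34}(x-z_j)\big).$$
A weight $W>0$ on $[-1,\infty)$ is called \emph{admissible} if $W'\ge0$, $|W^{(i)}|\lesssim W$ for $i\le3$, and $W(\sigma(t))\lesssim\la(t)^{-l}$ for some $l$.

Each argument uses finitely many indices $j\ge1$ and weights. The number $\la_*$ is small depending only on these and on the constants in \eqref{power}. The other constants may also depend on bounds for $\|u(t_0)\|_{H^1(I_1)}$, $\|Xu(t_0)\|_{L^2(I_1)}$ and the initial norms named in each statement. This uniformity is needed in Section \ref{cons}.

\subsection{Weighted estimates}
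By \eqref{power}, $\sigma_t=\la^{-2}(1+O(\la^{5/12}))$ and $|(\la^{3/4})_t|\lesssim\la^{-2+1/6}$. Hence
\begin{equation}\label{speed}
(z_j)_t=\la^{-2}\big(1+O(\la^{\frac16})\big),\qquad\pa_t\chi_j\le-\tfrac12\la^{-2}\pa_x\chi_j.
\end{equation}
Also by \eqref{power},
\begin{equation}\label{edge}
|u|\lesssim\la^{-\frac1{12}}\ \text{ on }[z_1,z_{j+1}],\qquad\|u_x\|_{L^2(I_1)}\lesssim\la^{-\frac38}.
\end{equation}
For every $\theta>0$ we have $|\chi''|+|\chi'''|\le C_\theta(\chi')^{1-\theta}$. Distinguishing whether or not $\chi'\ge\la^{1/(8\theta)}$, we get, for every $l$,
$$|\pa_x^2\chi_j|+|\pa_x^3\chi_j|\le C_l\big(\la^{-\frac{13}8}\pa_x\chi_j+\la^l\mathbf 1_{[z_j,z_{j+1}]}\big).$$
For admissible $W$, the weight $\Omega=\chi_jW$ therefore satisfies $\Omega_t\le0$ and
\begin{equation}\label{weight}
\tfrac12\Omega_t+|\Omega_{xxx}|+\la^{-1}W\pa_x\chi_j\le C\Omega+C\la X^{-2}\mathbf 1_{I_j}.
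\end{equation}

\begin{lemma}\label{bdd}
We have $\|u\|_{L^\infty(I_1)}+\|u\|_{H^1(I_2)}\lesssim1$. For admissible $W$,
\begin{equation}\label{uW}
\int_{I_3}u^2(t)W\lesssim1+\int_{I_2(t_0)}u^2(t_0)W.
\end{equation}
When the right side is bounded, $u^4\lesssim W^{-1}$ on $I_3$. In particular $u^4\lesssim X^{-2}$ on $I_3$.
\end{lemma}

\begin{proof}
By (F2), \eqref{edge} and \eqref{weight}, $\iint u^2|\pa_t\chi_1|\,dxdt\lesssim1$. Let $e=\int u_x^2\chi_1$. By \eqref{edge}, the oscillation of $u$ on $[z_1,z_2]$ is bounded. Moreover $\|u\|_{L^2(I_1)}\le C_0\alpha$, where $C_0$ denotes universal constants. Hence $\|u\|_{L^\infty(I_1)}^4\le C+C_0\alpha^2e$, and
$$\tilde e:=\int\big(u_x^2-\tfrac13u^6\big)\chi_1\ge\tfrac12e-C.$$
By (F2), \eqref{edge} and \eqref{weight}, $\tilde e_t\le C(1+e)(1+\int u^2|\pa_t\chi_1|)$. Gronwall's lemma bounds $e$, which gives the first claim. Then \eqref{uW} follows from (F2) and \eqref{weight} with $\Omega=\chi_2W$. Finally, $u^2(x)\le2\|u\|_{L^2(x,\infty)}\|u_x\|_{L^2(x,\infty)}$.
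\end{proof}

\begin{lemma}\label{airy}
Let $W$ be admissible, and let $v_t+v_{xxx}=H_x$ for $x>z_j(t)$, with $v$ continuous in time with values in some $H^{-l}$. Then
$$\sup_t\int_{I_{j+1}}v^2W+\iint_{I_{j+1}}v_x^2X^{-2}W\lesssim\int_{I_j(t_0)}v^2(t_0)W+\iint_{I_j}\big(X^{-2}v^2+X^2WH^2\big).$$
\end{lemma}

\begin{proof}
We may assume that $v$ is smooth and $W$ bounded. For this, mollify in $x$ using only values on the right, and replace $W$ by $W/(1+\theta W)$ with $\theta\to0$. Replacing $W$ by $(2-X^{-1})W$, we may also assume $W'\gtrsim X^{-2}W$. With $\Omega=\chi_jW$,
$$\frac d{dt}\int v^2\Omega=-3\int v_x^2\Omega_x+\int v^2(\Omega_t+\Omega_{xxx})-2\int H(v_x\Omega+v\Omega_x).$$
Since $\la\pa_x\chi_j\lesssim1$, the last term is at most
$$\int v_x^2\Omega_x+\int v^2(\la^{-1}W\pa_x\chi_j+\Omega)+C\int_{I_j}X^2WH^2.$$
We conclude by \eqref{weight} and Gronwall's lemma.
\end{proof}

\subsection{Gain of one derivative}

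\begin{lemma}\label{smooth}
For each integer $n\ge2$ there is $j=j(n)\ge3$ with the following property. Let $f$ be an $L^2$ solution of the Airy equation and $v=u-f$. Assume bounds on $\|f\|_{L^2}$, $\|u(t_0)\|_{H^{n-1}(I_1)}$ and $\|v(t_0)\|_{H^n(I_1)}$. Then $\sup_t\|v\|_{H^n(I_j)}\lesssim1$, and
\begin{equation}\label{vsmall}
\sup_t\|v\|_{H^n(I_j)}^2\lesssim\|v(t_0)\|_{H^n(I_1)}^2+\int_{t_0}^{t_1}\big(1+\|X^{-1}f\|_{H^n(-1,\infty)}^2\big)dt.
\end{equation}
Moreover $\|\pa_x^nv(t)\|_{L^2(U(t))}\to0$ as $t\to t_1$, for any intervals $U(t)\subset I_j(t)$ of length tending to $0$.
\end{lemma}

\begin{proof}
On a unit interval, $\|u^5\|_{H^k}\lesssim\|u\|_{L^\infty}^4\|u\|_{H^k}$. By Lemma \ref{bdd}, $\|Xu^5\|_{H^k(I_i)}\lesssim\|X^{-1}u\|_{H^k(I_i)}$ for $i\ge3$. Apply Lemma \ref{airy} with $W=1$ successively to $v,\pa_xv,\dots,\pa_x^kv$, starting from any $t_2\ge t_0$. With $i'=i+k+1$, we get
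\begin{multline}\label{iter}
\sup_{t\ge t_2}\|v\|_{H^k(I_{i'})}^2+\int_{t_2}^{t_1}\|X^{-1}v\|_{H^{k+1}(I_{i'})}^2dt\\
\lesssim\|v(t_2)\|_{H^k(I_i)}^2+\int_{t_2}^{t_1}\big(1+\|X^{-1}u\|_{H^k(I_i)}^2\big)dt.
\end{multline}
Take first $f=0$ and $k=1,\dots,n-1$. By induction, $\int\|X^{-1}u\|_{H^n(I_i)}^2dt\lesssim1$ for some $i=i(n)$. Then \eqref{iter} with the given $f$ and $k=n$ bounds $v$ in $H^n(I_{i+n+1})$. Let $j=i+2n+2$. One more application, with $u=f+v$ on the right side, gives \eqref{vsmall}.

For the last claim, let $f_2$ be the Airy solution whose value at $t_2$ is a bounded $H^n(\RR)$ extension of $v(t_2)|_{I_{i+n+1}}$. By \eqref{iter} applied with $f+f_2$, the quantity $\sup_{t\ge t_2}\|v-f_2\|_{H^n(I_j)}$ tends to $0$ as $t_2\to t_1$. For fixed $t_2$, the set $f_2([t_2,t_1])$ is compact in $H^n$. The claim follows.
\end{proof}

\subsection{The law of the scale}
Let $\Theta(y)=-c_Q^{-1}\int_{-\infty}^y\Lambda Q$, so that $\Theta(+\infty)=1$ and $\Theta-\frac12$ is odd. Following \cite{MMjams}, we set
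$$F=\la^{\frac12},\qquad\cI(t)=\int u(t,x)\,\Theta\Big(\frac{x-\sigma}\la\Big)dx,\qquad\Psi(t,x)=\int_x^\infty u(t).$$

\begin{lemma}\label{law}
For $t_0\le t\le t'<t_1$,
\begin{gather}
c_QF(t)\big(1+O(\la^{\frac16})\big)=\cI(t)-\Psi(t,z_j(t)),\label{law1}\\
|\cI(t')-\cI(t)|\lesssim\Big(\sup_{[t,t']}F\Big)\int_{s(t)}^{s(t')}(\la^2+b^2+\cD)\,ds,\label{law2}\\
|\Psi(t',x)-\Psi(t,x)|\lesssim(t'-t)^{\frac13}\quad\text{for }x\ge z_1(t').\label{law3}
\end{gather}
The bound \eqref{law3} also holds, for all $x$, for $\int_x^\infty f$ when $f$ is an Airy solution bounded in $\cX_2$.
\end{lemma}

\begin{proof}
We have $\cI=F\,(c_Q+\int\e\Theta)$. Up to exponentially small terms,
$$\cI-\Psi(t,z_j)-c_QF=F\int_{y<j\la^{-1/4}}\e\Theta,$$
which is $O(F\la^{1/6})$ by \eqref{power}. Next we use \eqref{eqe}, $L\Theta'=2Q/c_Q$ and $(Q,y\Theta')=(Q+\e,\Theta')=0$. They give
$$\cI_s=F\big[-2c_Q^{-1}(\e,Q)-\mu(\e,y\Theta')+(N,\Theta')\big].$$
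Then \eqref{law2} follows from \eqref{mod1} and $|b|\lesssim\la^2+\cN$.

Finally $\Psi_t=u_{xx}+u^5$, and $u$ is bounded on $[t,t']\times I_1(t')$. Mollifying on the right at scale $\theta\le1$ changes $\Psi$ by $O(\theta)$, and the result has time derivative $O(\theta^{-2})$. Take $\theta=(t'-t)^{1/3}$. The proof for $f$ is the same.
\end{proof}

\section{Description of the blow up driven by the tail}

Let $u$ satisfy \eqref{tail}. If $\sigma$ has a finite limit, we translate so that this limit is $0$. Section \ref{front} applies with $t_1=T$ and $t_0$ close to $T$. Let $F^*(t)=\sup_{[t,T)}F$. By \eqref{int} and \eqref{law2}, $\cI$ has a limit $\cI(T)$, and
\begin{equation}\label{IT}
\cI(t)=\cI(T)+o(F^*(t)).
\end{equation}

\subsection{Expansion at a finite point}

\begin{proposition}\label{exp}
Assume $\sigma\to0$. Let $n,f,v,j$ be as in Lemma \ref{smooth}, with $f(t_0)\in\cX_2$, and let $r=-z_j(t)$. Then $r\sim|\sigma|$, and $v(t)$ has a weak limit $v(T)$ in $H^n(0,\infty)$. There is a polynomial $\Gamma$ such that $\Phi(x)=\Gamma(x)-c_Q^{-1}\int_x^\infty f(T)$ satisfies
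\begin{equation}\label{FPhi}
F(t)=\Phi(-r)+o(r^{n+\frac12})+o(F^*(t)).
\end{equation}
Moreover $c_Q\Phi'=f(T)+v(T)+O(x^{n-1/2})$ as $x\downarrow0$.
\end{proposition}

\begin{proof}
By \eqref{speed}, $r$ decreases to $0$, $r\sim|\sigma|$, and $T-t\lesssim r(F^*)^4$. Thus $(T-t)^{1/3}=o(F^*)$.

Let $V(t,x)=\int_x^\infty v(t)$. By \eqref{law3}, $V(t)$ converges uniformly on $[0,\infty)$ to a function $V(T)$, with error $o(F^*)$. With the $H^n$ bound, this gives the weak limit $v(T)$. For $t\le T$, let $\Gamma_t$ be the Taylor polynomial of degree $n$ of $V(t)$ at $0^+$. By Lemma \ref{smooth},
$$\sup_{[-r,r]}|V(t)-\Gamma_t|\le r^{n+\frac12}\|\pa_x^nv(t)\|_{L^2(-r,r)}=o(r^{n+\frac12}).$$
The same bound holds for $V(T)-\Gamma_T$ on $[0,r]$. Hence $\Gamma_t-\Gamma_T=o(r^{n+1/2})+o(F^*)$ on $[0,r]$. By equivalence of norms on polynomials of degree at most $n$, this also holds on $[-r,r]$. Therefore
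$$\Psi(t,-r)=\int_{-r}^\infty f(T)+\Gamma_T(-r)+o(r^{n+\frac12})+o(F^*).$$
We conclude by \eqref{law1} and \eqref{IT}, with $c_Q\Gamma=\cI(T)-\Gamma_T$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
By Proposition \ref{rig} we may assume \eqref{tail}. It suffices to treat finite $m$. Let $n=\lfloor m\rfloor+1$, and let $f$ be the Airy solution with $f(t_0)=u(t_0)$. By (F3), $u(t_0)\in H^{n-1}(-1,\infty)$, and $f(t)$ is bounded in $H^m(-1,\infty)$ for $t$ near $T$. So Lemma \ref{smooth} applies, and
\begin{equation}\label{Hm}
\|u(t)\|_{H^m(I_j)}\lesssim1\quad\text{for $t$ near $T$}.
\end{equation}

\step1{The case $\sigma\to0$.}
The weak limit $u^*=f(T)+v(T)$ exists. In Proposition \ref{exp} we have $\Phi\in H^{m+1}(-1,1)$, and $\Phi(0)=0$ because $F\to0$. For integers $1\le k<m+\frac12$, we have $c_Q\Phi^{(k)}(0)=\pa_x^{k-1}u^*(0^+)$.

Suppose that one of these numbers is not zero, and take the least such $k$. Then \eqref{FPhi} reads $F=\kappa r^k+o(r^k)+o(F^*)$. Taking the supremum over later times gives $F^*\lesssim r^k$. So $F\sim\kappa r^k$, which forces $\kappa>0$. By \eqref{speed}, $T-t\sim\kappa^4r^{4k+1}/(4k+1)$, and \eqref{quant} follows.

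Suppose that they all vanish. By Sobolev embedding, $\Phi(-r)=O(r^\beta)$ for all $\beta<m+\frac12$, and $\Phi(-r)=o(r^{m+1/2})$ if $m+\frac12$ is not an integer. The same argument transfers these bounds to $F$. This gives (Degenerate), together with
\begin{equation}\label{little}
\la=o(r^{2m+1})\quad\text{if }m+\tfrac12\notin\mathbb N.
\end{equation}

\step2{The case $\sigma\to+\infty$.}
Choose an admissible weight $W$ with $W/X^m\to\infty$ so slowly that $\int_{x>0}u_0^2W<\infty$. By (F2), \eqref{uW} and Cauchy--Schwarz, $\Psi(t,z_3)=o(\sigma^{(1-m)/2})$. Then \eqref{law1} gives $\cI(T)=0$, and with \eqref{IT}, $F=o(\sigma^{(1-m)/2})+o(F^*)$. Hence $\la=o(\sigma^{1-m})$, which is (Degenerate).

\smallskip
The four regimes exclude one another by their asymptotics. \qed

\subsection{Proof of Theorem \ref{th2} (i)}
By (F1), $u$ or $-u$ stays in $\cT_\alpha$ near $T$, so Theorem \ref{th1} applies. (Soliton) is excluded by \eqref{en}. Only (Degenerate) needs an argument, and it suffices to treat finite $m$. Let $\nu_-=\frac{2m+1}{4m+3}$ and $\nu_+=\frac{m-1}{2m-3}$.

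\step1{Lower bound on the exponent.}
Fix $1<\beta<\beta'<m+\frac12$. We claim that near $T$,
\begin{equation}\label{pers}
F(t)^{4+\frac1\beta}\lesssim T-t.
\end{equation}
It suffices to consider times at which $F(t)=F^*(t)$ and $T-t\le F(t)^4$. Let $z=z_j$ and $d=F(t)^{1/\beta}$. We have $z(t)+d<\lim_Tz$, because $F=O(r^{\beta'})$ in the finite point case. By \eqref{law1}, \eqref{law3} and \eqref{IT}, for $t'\ge t$,
$$c_QF(t')=\cI(T)-\Psi(t,z(t'))+o(F(t)).$$
By \eqref{Hm}, $\Psi(t)$ differs from a polynomial of degree at most $n$ by $O(d^{\beta'})=o(F(t))$ on $[z(t),z(t)+d]$. So $F(t')/F(t)$ is within $o(1)$ of a polynomial of degree at most $n$ in the variable $(z(t')-z(t))/d\in[0,1]$. This polynomial is bounded by $2$ on $[0,1]$, hence uniformly Lipschitz there. Thus $F(t')\ge\frac12F(t)$ as long as $z(t')-z(t)\le cd$. By \eqref{speed}, $T-t\gtrsim F(t)^4d$, which is \eqref{pers}.

Letting $\beta\to m+\frac12$, we see that the lower limit in (i) is at least $\nu_-$.

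\step2{Upper bound on the exponent.}
Suppose $\la\lesssim(T-t)^\nu$ with $\nu>\frac12$. Since $\sigma_t\sim\la^{-2}$, we get $\sigma\gtrsim(T-t)^{1-2\nu}\to\infty$. On the other hand, $T-t\sim\int_\sigma^\infty\la^2d\sigma=o(\sigma^{3-2m})$. Hence $(2\nu-1)(2m-3)<1$, that is, $\nu<\nu_+$. So the lower limit lies in $[\nu_-,\nu_+]$.

\step3{Endpoints.}
If $\la\approx(T-t)^\nu$, the previous steps give $\nu_-\le\nu<\nu_+$. If $\nu=\nu_-$, then $\sigma$ converges and $\la\approx r^{2m+1}$. By \eqref{little}, $k=m+\frac12$ is an integer, and $\nu=\frac{2k}{4k+1}\in\Sigma_m$. \qed

\section{Existence of the regimes}\label{cons}

We prove Theorem \ref{th2} (ii). For $\nu=1$, apply \cite[Theorem 1.1]{MMR1} to $(1+\theta)Q$ with $\theta>0$ small. For the other exponents we start from a concentrated bubble and rescale at the end.

\subsection{Prepared data and a topological lemma}

\begin{lemma}\label{data}
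Let $\sigma_0\in\RR$. Let $\la_0>0$ and $\|g\|_{H^1}$ be small, with $g(\sigma_0)\le0$. Put $\phi(y)=\la_0^{1/2}g(\sigma_0+\la_0y)$. There are $c_0,c_1,c_2=O(\la_0)$, continuous in $(\la_0,\sigma_0,g)$, such that
$$\e_0=\phi+\phi(0)\Big(\frac{2Z}{c_Q}-1\Big)\chi(2+\la_0y)+c_0Q+c_1\Lambda Q+c_2Q'$$
satisfies the orthogonality conditions in \eqref{dec}, and the function $\la_0^{-1/2}(Q+\e_0)((x-\sigma_0)/\la_0)$ has energy $-1$. These data satisfy \eqref{M} with a universal $M$, and $\|\e_0\|_{H^1}\lesssim\|g\|_{H^1}+\la_0$.
\end{lemma}

\begin{proof}
The sum of the first two terms is $2\phi(0)Z/c_Q+e$, where $e(0)=0$ and $\|e_y\|_{L^2}\lesssim\la_0$. Since $Z\perp Q,Q',\Lambda Q$, orthogonality determines $c_1,c_2=O(\la_0)$. By \eqref{en}, $E(Q+\e_0)=-c_0\int Q^2+O(\la_0+c_0^2)$, and this function has negative derivative in $c_0$ near $0$. It equals $-\la_0^2$ for a unique small $c_0$, which is $O(\la_0)$. In case (II) we then have $b=O(\la_0)$, $p=2\phi(0)/c_Q+O(\la_0)$ and $\|\eta_y\|_{L^2}\lesssim\la_0$. Since $-\la_0^{1/2}\le\phi(0)\le0$, \eqref{M} follows.
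\end{proof}

On $I_1$ these data differ from $g$ by a smooth tail, which is smaller than any power of $\la_0$ in all the norms used below. They lie in $\cX_m$, or in the Schwartz class, when $g$ does. By (F1) and \eqref{int}, the solution stays in $\cT_\alpha$, and
\begin{equation}\label{smallint}
\int(b^2+\cD)\,ds\to0\quad\text{as }\|g\|_{H^1}+\la_0\to0.
\end{equation}

In the next lemma, $|\cdot|$ is the maximum norm on $\RR^N$.

\begin{lemma}\label{top}
Let $\Xi(\tau,\pi)\in\RR^N$ be continuous on a relatively open set $\{0\le\tau<\tau^*(\pi)\}$ of $[0,\infty)\times[-1,1]^N$, with $\tau^*>0$. Assume that $|\Xi(0,\pi)-\pi|<\frac12$. Assume also that $|\Xi(\tau,\pi)|>\frac12$ implies $\Xi(\tau',\pi)\ne0$ for all $\tau'\ge\tau$. Then there is $\pi$ such that $|\Xi(\tau,\pi)|\le\frac12$ for all $\tau<\tau^*(\pi)$.
\end{lemma}

\begin{proof}
Otherwise, the open set where $\max_{[0,\tau]}|\Xi(\cdot,\pi)|>\frac12$ has a nonempty interval as fiber over each $\pi$. A partition of unity gives a continuous section $\tau(\pi)$. The map $\pi\mapsto\Xi(\tau(\pi),\pi)$ has no zero on the cube. On the boundary, $\Xi(\theta\tau(\pi),\pi)\ne0$ for $0\le\theta\le1$, so this map has degree one. This is a contradiction.
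\end{proof}

\subsection{Blow up at a finite point}
Let $\nu=\frac{2\beta}{4\beta+1}$, where $\beta$ is a positive integer or $\beta>m+\frac12$. This covers $\Sigma_m\cap(0,\frac12)$. Let $n$ be the least integer with $n\ge\max(3,\beta-\frac12)$. Fix $\psi\in C_c^\infty$ equal to $1$ on $[-1,1]$. For $\kappa>0$ small, set
$$\Phi_0=\kappa(-x)^\beta\psi\quad(\beta\in\mathbb N),\qquad\Phi_0=\kappa\max(-x,0)^\beta\psi\quad(\beta\notin\mathbb N).$$
Let $f$ be the Airy solution with $f(0)=c_Q\Phi_0'$. By (F3), $f(t)\in H^{n-1}\cap\cX_m$ for all $t$. It is a Schwartz function if $\beta\in\mathbb N$.

\step1{The family of data.}
Let $\gamma=1/(10\lceil\beta\rceil)$ and let $r_0>0$ be small. For $\pi=(\pi_*,(\pi_i)_{0\le i<\beta})$ in the cube $[-1,1]^{1+\lceil\beta\rceil}$, put
$$t_0=\pi_*r_0^{4\beta},\qquad\sigma_0=-r_0,\qquad d(x)=\gamma\kappa\sum_{0\le i<\beta}\pi_ir_0^{\beta-i}x^i,$$
$$\la_0^{\frac12}=(\Phi_0+d)(\sigma_0),\qquad g=f(t_0)+c_Q(\psi d)'.$$
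Since $f(0)\in H^2$, we have $\|f(t_0)-f(0)\|_{L^\infty}\lesssim|t_0|^{1/2}$. Also $|d'(\sigma_0)|\le\frac1{10}|\Phi_0'(\sigma_0)|$. So $g(\sigma_0)<0$. Let $u$ be the solution with the data of Lemma \ref{data} at time $t_0$.

Set $v=u-f$ and $r=-z_{j(n)}$. Let $[t_0,t_1)$ be the maximal interval on which $u$ exists, $r>0$, and
\begin{equation}\label{boot}
\tfrac12\kappa r^\beta<F<2\kappa r^\beta.
\end{equation}
By Proposition \ref{H1}, \eqref{speed} and a continuity argument, $r$ decreases on this interval, and Section \ref{front} applies uniformly in $\pi$ and $r_0$. In particular
\begin{equation}\label{time}
t_1-t\lesssim r(t)^{4\beta+1}.
\end{equation}
In step 2, $o(1)$ refers to $r_0\to0$ with $\kappa$ fixed.

\step2{The unstable modes.}
By \eqref{vsmall}, \eqref{time} and (F3), $\sup_t\|v\|_{H^n(-r,\infty)}=o(1)$. Define
$$Y(t,x)=\frac1{c_Q}\Big(\cI(t)-\int_x^\infty v(t)\Big),\qquad y_i(t)=\frac{\pa_x^iY(t,0)}{i!},\qquad\Xi=\Big(\frac t{r^{4\beta}},\Big(\frac{y_i}{\gamma\kappa r^{\beta-i}}\Big)_{0\le i<\beta}\Big).$$
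The map $\Xi$ is continuous in $(t-t_0,\pi)$. This follows from the continuity of the flow in $H^1$, interpolated with the uniform $H^n$ and weighted bounds. Since $\beta\le n+\frac12$, Taylor's formula gives
\begin{equation}\label{tay}
Y(t,x)=\sum_{i<\beta}y_i(t)x^i+o(1)|x|^\beta\quad\text{for }-r(t)\le x\le1.
\end{equation}
By Lemma \ref{law},
\begin{equation}\label{lawY}
(1+o(1))F=\kappa r^\beta+Y(t,-r)+O(|t|^{\frac13}).
\end{equation}
At $t_0$ we have $Y=\cI/c_Q+d$ near $0$, up to negligible terms. So \eqref{lawY} gives $\cI(t_0)=o(r_0^\beta)$, and $\Xi(t_0)=\pi+o(1)$.

Let $t\le t'<t_1$. By \eqref{law2}, \eqref{law3}, \eqref{smallint} and \eqref{time},
$$|Y(t',x)-Y(t,x)|\le(\theta_\kappa\kappa+o(1))\,r(t)^\beta\quad\text{for }0\le x\le r(t),$$
where $\theta_\kappa\to0$ as $\kappa\to0$. We use \eqref{tay} and the equivalence of norms on polynomials. Taking $\kappa$ and then $r_0$ small, we get
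$$|y_i(t')-y_i(t)|\le\tfrac14\gamma\kappa\,r(t)^{\beta-i},\qquad|t'-t|\le\tfrac14r(t)^{4\beta}.$$
So a component of $\Xi$ whose modulus exceeds $\frac12$ never vanishes afterwards.

\step3{Conclusion.}
Lemma \ref{top} gives $\pi$ with $|\Xi|\le\frac12$ on $[t_0,t_1)$. By \eqref{tay} and \eqref{lawY}, $|F/(\kappa r^\beta)-1|\le\frac1{10}$, which improves \eqref{boot}. Hence $t_1$ is the maximal time of existence. It is finite, so $\la\to0$, $r\to0$ and $t_1=0$.

Proposition \ref{exp} now gives $F=\kappa r^\beta+\Gamma(-r)+o(r^\beta)$ as $t\to0$, with $\Gamma$ a polynomial. By \eqref{boot}, $\Gamma(-r)/r^\beta$ is bounded, so it converges. Thus $F\sim\kappa'r^\beta$ with $\kappa'>0$. By \eqref{speed}, $\la\sim C|t|^\nu$ with $C>0$.

\subsection{Blow up at infinity}
If $\nu=\frac{2\beta}{4\beta-1}$ with $\beta>\frac{m-1}2$, take
$$\Phi_0(t,x)=x^{-\beta},\qquad W_0=X^{2\beta},\qquad W=X^{2\beta+2}.$$
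If $\nu=\frac12$, take
$$\Phi_0(t,x)=e^{t-x},\qquad W_0=e^{3x/2},\qquad W=e^{3x}.$$
These cases cover $\Sigma_m\cap[\frac12,1)$. For $\sigma_0$ large and $\pi\in[-1,1]$, we use Lemma \ref{data} at $t_0=0$ with
$$g=c_Q\,\pa_x\Phi_0(0,x)\,\chi(x-\sigma_0+2),\qquad\la_0^{\frac12}=\Big(1+\frac\pi{10}\Big)\Phi_0(0,\sigma_0).$$
Then $g\in\cX_m$, and $g$ is a Schwartz function when $\nu=\frac12$.

Let $z=z_4$, and let $[0,t_1)$ be the maximal interval on which $u$ exists and $\frac12<F/\Phi_0(0,z)<2$. As before, Section \ref{front} applies uniformly. The weights $W_0,W$ are admissible. Since $\beta>\frac12$, both $t_1$ and $\int\la^2ds\approx\int\la\,dz$ tend to $0$ as $\sigma_0\to\infty$.

On $I_3$, the function $v=u-c_Q\pa_x\Phi_0$ solves $v_t+v_{xxx}=H_x$, with $H=-u^5-c_Q(\pa_t+\pa_x^3)\Phi_0$. Lemma \ref{bdd}, with the weights $X^2$ and $W_0$, gives $\int_{I_3}X^2WH^2\lesssim1$. By Lemma \ref{airy}, $\int_{I_4}v^2W\lesssim1$, and so $\int_z^\infty|v|=o(\Phi_0(0,z))$. Then \eqref{law1} becomes
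\begin{equation}\label{lawinf}
F=(1+o(1))\,\Phi_0(t,z)+\cI/c_Q,
\end{equation}
where $o(1)\to0$ as $z\to\infty$, uniformly in $\pi$ and $\sigma_0$.

Let $\Xi=10\,\cI/(c_Q\Phi_0(0,z))$. By \eqref{lawinf}, $\Xi(0)=\pi+o(1)$. By \eqref{law2} and \eqref{smallint}, the variation of $\cI$ after time $t$ is at most $\frac1{40}c_Q\Phi_0(0,z(t))$ for $\sigma_0$ large. Lemma \ref{top} gives $\pi$ with $|\Xi|\le\frac12$ on $[0,t_1)$.

For this $\pi$, \eqref{lawinf} improves the bound on $F$. So $t_1=T<\infty$, $z\to\infty$ and $\cI\to0$. Now \eqref{law2} gives $\cI=o(\Phi_0(0,z))$ as $t\to T$, hence $F\sim\Phi_0(T,z)$. By \eqref{speed},
$$\la\sim\big((4\beta-1)(T-t)\big)^{\frac{2\beta}{4\beta-1}},\qquad\text{respectively}\qquad\la\sim2(T-t)^{\frac12}.$$

In all cases, scaling and translation turn the data into $Q+\e_0$. These data have negative energy, and $\|\e_0\|_{H^1}$ is as small as we wish. This completes the proof of Theorem \ref{th2}. \qed

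\appendix
\section{Proof of Lemma \ref{lin}}

We combine the exponentially weighted spaces of Pego and Weinstein \cite{PW} with a linear version of the energy--virial functional of \cite{MMR1}. We need two coercivity properties, from \cite[Lemma 2.1]{MMR1} and \cite[Proposition 4]{MMjmpa}; the second is restated in the appendix of \cite{MMR1}. For $w\in H^1$, each of the forms
$$(Lw,w),\qquad\mathcal V(w)=\int3w_y^2+w^2-5Q^4w^2+20yQ'Q^3w^2$$
is bounded below by $c\|w\|_{H^1}^2-C[(w,Q)^2+(w,\Lambda Q)^2+(w,y\Lambda Q)^2]$.

The operator $e^{ay}(\pa_y-\pa_y^3)e^{-ay}$ has a symbol with real part $-3ak^2-a+a^3$ at frequency $k$. Its semigroup therefore smooths like the heat flow. By Duhamel's formula, $\cL$ generates a semigroup on each $H_a^l$, and $e^{\tau\cL}$ maps $H_a^{-2}$ into every $H_a^l$ for $\tau>0$. We claim that for $a$ small,
\begin{equation}\label{decay}
\|\Pi e^{\tau\cL}v\|_{H_a^{-2}}\le C_ae^{-ca\tau}\|v\|_{H_a^{-2}}.
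\end{equation}

Let $\Pi'$ be the projection along $\mathcal Z$ onto $\{Q,\Lambda Q,y\Lambda Q\}^\perp$. Since $\Pi=\Pi\Pi'$, it suffices to estimate $\eta=\Pi'e^{\tau\cL}v$ for $\tau\ge1$. This function solves
$$\eta_\tau=\cL\eta+n_1\Lambda Q+n_2Q',\qquad|n_1|+|n_2|\lesssim\|\eta\|_\loc.$$
There is no term in $P$, because $(\cL\eta,Q)=0$. Set
$$w=e^{ay}\eta,\quad\varphi=e^{2ay},\quad\psi=\exp\big(2ay\,\chi(\sqrt a|y|-1)\big),\quad\cG=\int(\eta_y^2-5Q^4\eta^2)\psi+\eta^2\varphi.$$
We have $\psi'\ge0$, $\psi=(1+O(\sqrt a))\varphi$, $\psi'''=O(a^2)\varphi$, and $\psi=1$ for $|y|\le a^{-1/2}$. The three scalar products of $w$ above are $O(a)\|w\|_{L^2}$. Hence $\cG\approx\|w\|_{H^1}^2$ for $a$ small.

We differentiate $\cG$. Products of functions in $\mathcal Y$ with $\psi-1$ or its derivatives are exponentially small in $a^{-1/2}$, so
\begin{align*}
\cG_\tau={}&-\int\big[3\psi'\eta_{yy}^2+(3\varphi'+\psi'-\psi''')\eta_y^2+(\varphi'-\varphi''')\eta^2\big]\\
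&+\int\big[5Q^4\varphi'-20Q^3Q'(\varphi-1)\big]\eta^2\\
&+2\big(n_1\Lambda Q+n_2Q',\,L\eta+(\varphi-1)\eta\big)+O(a^2)\|w\|_{H^1}^2.
\end{align*}
In the localized terms, $\varphi-1$ may be replaced by $2ay$, with error $O(a^2)\|w\|_{H^1}^2$. The terms in $n_1,n_2$ then vanish, since $\eta$ is orthogonal to $L\Lambda Q$, $y\Lambda Q$ and $yQ'$. Thus
$$\cG_\tau\le-2a\mathcal V(w)+Ca^2\|w\|_{H^1}^2\le-ca\,\cG,$$
which proves \eqref{decay}.

Finally, set
$$B(v,v')=\int_0^\infty(\Pi e^{\tau\cL}v,\Pi e^{\tau\cL}v')_{H_a^{-2}}\,d\tau.$$
This form is bounded by \eqref{decay}. It vanishes when $v'\in\mathcal Z$, because $\mathcal Z$ is invariant. For $v\in H_a^1$,
$$2B(v,\cL v)=\int_0^\infty\pa_\tau\|\Pi e^{\tau\cL}v\|_{H_a^{-2}}^2\,d\tau=-\|\Pi v\|_{H_a^{-2}}^2.$$
This proves Lemma \ref{lin}. \qed

\end{document}
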